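\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\title[Sum-level asymptotics for Kleinian groups]{Effective sum-level asymptotics for geometrically finite Kleinian groups in every word metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The decay of the sum-level sets of continued fractions is a statement about the Poincar\'e series of the modular group, ordered by word length. Kesseb\"ohmer and Stratmann found the order of magnitude of such series over word balls in essentially free Kleinian groups. We determine their asymptotic behavior on individual word spheres, with a power-saving error term, for every non-elementary geometrically finite group in every dimension and every finite generating set. We also prove that the weighted spheres equidistribute, up to a period which cannot be removed.
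\end{abstract}

\maketitle

\section{Introduction}

Gauss's problem on continued fractions has a counterpart for the Farey map $F$ of $[0,1]$, whose inverse branches are $x/(1+x)$ and $1/(1+x)$. Writing $\lambda$ for Lebesgue measure, Kesseb\"ohmer and Stratmann \cite{KS1,KS3} showed that
\begin{equation}\label{farey}
\lambda(F^{-n}[u,1])\sim\frac{\log(1/u)}{\log n}\qquad(n\to\infty)
\end{equation}
for $u\in(0,1)$. When $u=1/2$, these preimages are the sum-level sets of continued fractions. Heersink \cite{H} proved \eqref{farey} with relative error $O(1/\log n)$. Higher-order results for interval maps with an indifferent fixed point come from the operator renewal theory of Melbourne and Terhesiu \cite{MT}.

The set $F^{-n}[u,1]$ is the union of the intervals $g[u,1]$, where $g$ runs over the words of length $n$ in the inverse branches. The length of $g[u,1]$ is comparable to $e^{-\dist(i,gi)}$, where $\dist$ is hyperbolic distance. Thus \eqref{farey} describes how a Poincar\'e series diverges when its terms are ordered by word length. We study this question for Kleinian groups in general.

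Let $\Gamma$ be a non-elementary, geometrically finite, discrete group of isometries of the hyperbolic ball $\B\subset\R^d$, $d\geq2$. Let $\Lambda$ be its limit set, $\delta$ its critical exponent, and $|g|$ the word length for a finite symmetric generating set $S$. Put $\rho(g):=\dist(0,g(0))$. If $\Gamma$ has cusps and $k$ is their largest rank, let
\[\alpha:=2\delta-k,\]
which is positive by Beardon's theorem \cite{Be}. If there are no cusps, put $\alpha:=2$.

Kesseb\"ohmer and Stratmann \cite[Theorem 1.1]{KS2} considered essentially free groups with cusps, which are free products of cyclic loxodromic and abelian parabolic groups, with their natural generators. Using the Markov map of Stadlbauer and Stratmann \cite{SS}, they proved
\begin{equation}\label{KS}
\sum_{|g|\leq n}e^{-\delta\rho(g)}\asymp
\begin{cases}n^\alpha&\mbox{if }\alpha<1,\\ n/\log n&\mbox{if }\alpha=1,\\ n&\mbox{if }\alpha>1.\end{cases}
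\end{equation}
Breitkopf, Kesseb\"ohmer and Pohl \cite{BKP} extended the equidistribution results of \cite{KS1} to Hecke triangle groups, again with natural generators. Both works depend on a boundary map whose iterates read off word geodesics. Our aim is to remove the restrictions on the group and on the generators, and to obtain effective asymptotics on each sphere.

Throughout, $c,C,\eps$ denote positive constants which may change from line to line. They and all implied constants may depend on $\Gamma$ and $S$. We use Ramanujan's integral
\[I(x):=\int_0^\infty\frac{e^{-xt}\,dt}{t(\pi^2+\log^2t)}=\frac1{\log x}+O\left(\frac1{\log^2x}\right),\qquad(x\to\infty)\]
which has a complete asymptotic expansion in powers of $1/\log x$. For surfaces of finite area our result is the following.

\begin{theorem}\label{T1}
Let $\Gamma<\mathrm{PSL}_2(\R)$ be a non-uniform lattice with any finite symmetric generating set. Choose a primitive parabolic element $p_j$ for each cusp, and let $\tau:=\sum_j\lim_{l\to\infty}|p_j^l|/l$. For each point $z$ of the hyperbolic plane there are $B,\eps>0$ and a positive periodic sequence $(c_n)$ of mean $1$ such that
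\[\sum_{|g|=n}e^{-\dist(z,gz)}=\frac{\pi^2}{2\tau}\,c_nI(Bn)+O(n^{-\eps}).\qquad(n\to\infty)\]
In particular,
\[\sum_{|g|\leq n}e^{-\dist(z,gz)}=\frac{\pi^2}{2\tau}\,\frac n{\log n}\left(1+O\left(\frac1{\log n}\right)\right).\qquad(n\to\infty)\]
\end{theorem}

The leading constant depends neither on the hyperbolic structure nor on $z$. To define it in general, let $\mu$ be the Patterson--Sullivan probability measure seen from $0$, and let $P_j$ represent the conjugacy classes of stabilizers of parabolic points. Choose a M\"obius map $\sigma_j$ from $\B$ to the upper half-space which sends the fixed point of $P_j$ to $\infty$. We can arrange that $P_j$ preserves a linear subspace $V_j\subseteq\R^{d-1}$, on which a normal subgroup $T_j\cong\Z^{k_j}$ of finite index acts as a lattice of translations. Let $v_j$ be its covolume. Let $m_j$ be the mass that the $P_j$-invariant measure $\mu_j:=(\sigma_j)_*(|\sigma_j'|^\delta\mu)$ gives to a fundamental domain of $T_j$ in $\R^{d-1}$. By Lemma \ref{Lgeo} below, the stable length $\lim_l|p^l|/l$ on $T_j$ extends to a norm $\|\cdot\|_j$ on $V_j$. Define
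\[\kappa:=\sum_{j:\,k_j=k}\frac{m_j^2}{[P_j:T_j]\,v_j}\int_{\{x\in V_j:\|x\|_j>1\}}\frac{dx}{|x|^{2\delta}}.\]
Finally, let $W(g):=|g'(0)|^\delta=(\cosh\frac12\rho(g))^{-2\delta}$, and for a Lipschitz function $\varphi$ on $\overline\B\times\overline\B$ put
\[Z_n(\varphi):=\sum_{|g|=n}W(g)\,\varphi(g(0),g^{-1}(0)),\qquad\|\varphi\|:=\sup|\varphi|+\mathrm{Lip}(\varphi).\]

\begin{theorem}\label{T2}
Let $\Gamma$ be non-elementary and geometrically finite, and let $S$ be any finite symmetric generating set. There exist $B,\eps>0$, an integer $q\geq1$, and non-zero measures $\nu_n$ on $\Lambda\times\Lambda$, depending only on $n$ modulo $q$, such that:
\begin{enumerate}[(a)]
\item for every Lipschitz function $\varphi$,
\[Z_n(\varphi)=A_n\left(\int\varphi\,d\nu_n+O(\|\varphi\|n^{-\eps})\right),\qquad
A_n:=\begin{cases}\dfrac{\sin\pi\alpha}{\pi\kappa}\,n^{\alpha-1}&\mbox{if }\alpha<1,\\[6pt] \kappa^{-1}I(Bn)&\mbox{if }\alpha=1,\\ B&\mbox{if }\alpha>1;\end{cases}\]
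\item $(\nu_1+\cdots+\nu_q)/q=\mu\otimes\mu$.
\end{enumerate}
\end{theorem}

Lemma \ref{Lgeo} gives $W(g)=4^\delta e^{-\delta\rho(g)}(1+O(|g|^{-2}))$. Hence, for all $\Gamma$ and $S$, the sum in \eqref{KS} is asymptotic to $4^{-\delta}(A_1+\cdots+A_n)$. To deduce Theorem \ref{T1}, move $z$ to $0$. Here $\delta=k=\alpha=1$, $T_j=P_j$ and $d\mu_j=dx/2\pi$. If $\tau_j$ is the stable length of $p_j$, then
\[\kappa=\sum_j\frac{(v_j/2\pi)^2}{v_j}\int_{|x|>v_j/\tau_j}\frac{dx}{x^2}=\frac\tau{2\pi^2},\]
and it remains to take $\varphi=1$.

For groups without cusps, results of this kind are accessible through Cannon's coding \cite{C} and thermodynamic formalism (see \cite{CF,PS}), and our interest is in groups with cusps. For these, Gadre, Maher and Tiozzo \cite{GMT} studied word length along typical geodesics of surfaces, and Li and Pan \cite{LP} gave a countable coding of the geodesic flow.

We do not code word geodesics. We first factor the elements of $\Gamma$ in a way that does not involve $S$, adapting the nice sets of Rivera-Letelier \cite{RL}. A regeneration argument in the spirit of Lalley \cite{L} makes the weight $W$ exactly multiplicative. An estimate of Floyd \cite{F} then shows that word length is exactly additive once finitely many states, similar to Cannon's cone types, are recorded. This reduces $Z_n$ to finitely many scalar renewal sequences, which we treat by the methods of Garsia and Lamperti \cite{GL}, Erickson \cite{E} and Doney \cite{D}.

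\begin{remark}
The period is necessary. Take $\mathrm{PSL}_2(\Z)=\langle x\rangle*\langle y\rangle$ with $x^2=y^3=1$, and $S=\{x,y^{\pm1}\}$. The words beginning with $x$ and those beginning with $y^{\pm1}$ accumulate on complementary arcs. A reduced word begins and ends with letters from the same factor exactly when its length is odd. So $\nu_n$ and $\nu_{n+1}$ are mutually singular.
\end{remark}

\section{Proof of Theorem \ref{T2}}

\subsection{Word length and cusp excursions}
Put $[x,y]^2:=1-2x\cdot y+|x|^2|y|^2$, so that $|x-y|\leq[x,y]\leq2$ on $\overline\B$. Every isometry $g$ satisfies
\begin{equation}\label{mob}
|g'(x)|=\frac{1-|g(0)|^2}{[x,g^{-1}(0)]^2},\qquad|gx-gy|^2=|g'(x)||g'(y)||x-y|^2.
\end{equation}
Since $\Lambda$ is uncountable, we can fix distinct $\xi^-,\xi^+\in\Lambda$ which are not the two fixed points of a loxodromic element. We may assume that $\xi^-=-\xi^+$, because the theorem is invariant under conjugation by an isometry $\sigma$. Indeed, by \eqref{mob},
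\[|(\sigma^{-1}g\sigma)'(0)|=|(\sigma^{-1})'(g\sigma(0))|\,|(\sigma^{-1})'(g^{-1}(0))|\,|g'(0)|.\]
Lemma \ref{Lgeo}(b), which does not depend on the base point, gives $|g^{\pm1}\sigma(0)-g^{\pm1}(0)|\ll|g|^{-2}$. So the new factors can be absorbed into $\varphi$. They transform $\mu\otimes\mu$ into its analogue for $\sigma^{-1}\Gamma\sigma$ up to normalization, and $\kappa^{-1}\mu\otimes\mu$ does not depend on the normalization of $\mu$.

We use the following standard facts \cite{Bo,R,Su}.
\begin{itemize}
\item There is a $\Gamma$-invariant family of horoballs at the parabolic points, at distance at least $1$ from each other and from $\Gamma(0)$, outside of which $\Gamma$ acts cocompactly on the convex hull of $\Lambda$. The set $\sigma_j\Lambda\setminus\{\infty\}$ lies within bounded distance of $V_j$.
\item The measure $\mu$ has no atoms, has support $\Lambda$, and is the only probability measure on $\Lambda$ with $\mu(gE)=\int_E|g'|^\delta d\mu$ for all $g$ and $E$. Also $\sum_{\rho(g)\leq T}W(g)\ll T$ for $T\geq1$.
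\item The measure $dm:=|x-y|^{-2\delta}d\mu(x)d\mu(y)$ is $\Gamma$-invariant, and the associated measure for the geodesic flow is finite and ergodic. Hence $\mu$-almost every $y$ is \emph{typical}: for all $x\in\overline\B\setminus\{y\}$ and distinct $\eta^\pm\in\Lambda$, there are $h_i\in\Gamma$ with $h_i(0)\to y$ and $h_i^{-1}(x,y)\to(\eta^-,\eta^+)$.
\end{itemize}

An \emph{excursion} of a geodesic in the convex hull is a complete passage through one of the horoballs. Move this horoball to $\infty$ by an element of $\sigma_j\Gamma$. The \emph{size} of the excursion is the norm $\|\cdot\|_j$ of the projection to $V_j$ of the vector joining its endpoints. The endpoints lie within bounded distance of $h(0)$ and $hp(0)$ for some $h\in\Gamma$ and $p\in T_j$. The size is $\|p\|_j+O(1)$, and the hyperbolic length is $\rho(p)+O(1)=2\log(1+\|p\|_j)+O(1)$.

\begin{lemma}\label{Lgeo}
\begin{enumerate}[(a)]
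\item There is a norm $\|\cdot\|_j$ on $V_j$ with $|p|=\|p\|_j+O(1)$ for $p\in T_j$.
\item $|g|\ll e^{\rho(g)/2}$ for all $g\in\Gamma$.
\item For each $R$ there is a finite set $\Omega\subset\Gamma$ such that, if the segment from $g(0)$ to $h(0)$ passes within $R$ of $0$, then every word geodesic from $g$ to $h$ meets $\Omega$.
\item For $T,n\geq1$, we have $\sum_{\rho(g)\leq T,\,|g|=n}W(g)\ll T^{3+\alpha}n^{-1-\alpha}$.
\end{enumerate}
\end{lemma}

Part (a) is a case of Burago's theorem \cite{Bu}, and (b) and (c) go back to \cite{F}.

\begin{proof}
(a) The group $\Gamma$ is hyperbolic relative to the $P_j$. By \cite[Lemma 4.15]{DS}, word geodesics with endpoints in $P_j$ stay in a fixed neighborhood of $P_j$. This neighborhood spans a connected graph on which $T_j$ acts freely with finite quotient. Each closed walk $\gamma$ in the quotient has a length $l_\gamma$ and a displacement $x_\gamma\in T_j$. Take as unit ball the convex hull of the points $x_\gamma/l_\gamma$ with $\gamma$ simple. Closed walks decompose into simple ones, so $\|p\|_j\leq|p|$.

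Conversely, write $p=\sum t_\gamma x_\gamma$ with $t_\gamma\geq0$ and $\sum t_\gamma l_\gamma=\|p\|_j$. Insert $\lfloor t_\gamma\rfloor$ copies of each $\gamma$ into a fixed closed walk through all vertices. The result has length at most $\|p\|_j+O(1)$ and displacement $p+O(1)$.

(b) Consider a segment in the convex hull whose ends are at distance less than $1$ from $0$ and $g(0)$. It has $O(1+\rho(g))$ excursions, of sizes $t_1\geq t_2\geq\cdots$, where $t_1:=0$ if there are none. The rest of the segment stays within bounded distance of $\Gamma(0)$. By (a) and the triangle inequality,
\begin{equation}\label{sizes}
\big||g|-t_1\big|\leq t_2+t_3+\cdots+O(1+\rho(g)).
\end{equation}
An excursion of length $l$ has size $O(e^{l/2})$, and $e^{l/2}-1$ is superadditive. This proves (b).

(c) By (b), adjacent vertices $x,xs$ satisfy $|x(0)-xs(0)|\ll e^{-\rho(x)}\ll|x|^{-2}$. A word geodesic has at most $2l+1$ vertices of word length at most $l$. Suppose that a word geodesic from $g$ to $h$ avoids the word ball of radius $l$. Summing dyadically, we find that $g(0)$ and $h(0)$ are within $O(1/l)$ of each other and of $\partial\B$. For large $l$ this contradicts the hypothesis.

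(d) If $n\leq CT$, use $\sum_{\rho(g)\leq T}W(g)\ll T$. Otherwise the segment from $0$ to $g(0)$ has an excursion of size $\gg n/T$, by \eqref{sizes}. Cutting at its endpoints gives $g=g_1pg_2$ with $p\in T_j$ and $|p|\gg n/T$. Along this product $\rho$ is additive up to $O(1)$, and so is word length, by (c). Thus $g_1$ and $g_2$ confine $\|p\|_j$ to an interval of bounded length. Since
\begin{equation}\label{par}
\sum_{p\in T_j,\ l\leq\|p\|_j<l+1}W(p)\ll l^{k_j-1-2\delta}\leq l^{-1-\alpha}\qquad(l\geq1),
\end{equation}
the sum is $O(T^2(n/T)^{-1-\alpha})$.
\end{proof}

\subsection{A factorization of $\Gamma$}
Let $K$ be the subgroup fixing $\xi^-$ and $\xi^+$. It has no loxodromic elements, so it fixes $0$. It is therefore a finite group of orthogonal maps, of order $N$, say. Put $D_r^\pm:=\{x\in\overline\B:|x-\xi^\pm|<r\}$ and $D^\pm:=D^\pm_{1/100}$. By \eqref{mob}, if $h^{-1}(0)\in D^-$, then on $D^+$
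\begin{equation}\label{dist}
|h'(0)|/4\leq|h'|<|h'(0)|,\qquad|h'|\leq1/100,\qquad\log|h'|\mbox{ is $2$-Lipschitz}.
\end{equation}
The same holds with the signs exchanged. Call $h$ \emph{forward} if $h(0)\in D^+$ and $h^{-1}(0)\in D^-$. Every geodesic from $D^-$ to $D^+$ passes at distance less than $1$ from $0$.

\begin{lemma}\label{Lnice}
There are $K$-invariant neighborhoods $U^\pm\subset D^\pm$ of $\xi^\pm$, open in $\overline\B$, with the following properties. The set
\[G:=\{h\in\Gamma\setminus K:hU^+\subseteq U^+,\ h^{-1}U^-\subseteq U^-\}\]
is a semigroup of forward elements. If $h\in\Gamma\setminus K$ and both $hU^+\cap U^+$ and $hU^-\cap U^-$ are non-empty, then $h\in G$ or $h^{-1}\in G$.
\end{lemma}

\begin{proof}
Call $h\in\Gamma\setminus K$ an \emph{$r$-return} if $hD_r^\pm$ meets $D_r^\pm$ for both signs. Suppose that $h_i$ is an $r_i$-return and $r_i\to0$. Then $\rho(h_i)\to\infty$, since an element occurring infinitely often would lie in $K$. A geodesic from $D_{r_i}^-\cap h_iD_{r_i}^-$ to $D_{r_i}^+\cap h_iD_{r_i}^+$ passes within $o(1)$ of both $0$ and $h_i(0)$. After inverting $h_i$ if necessary, it passes $0$ first, and then $h_i^{\pm1}(0)\to\xi^\pm$. We can therefore fix $r<1/400$ such that every $4r$-return is forward or has a forward inverse.

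Call the sets $hD_{2r}^+$, with $h$ a forward $2r$-return, \emph{cells}. Consider a finite family of distinct cells with connected intersection graph, and let $h_1D_{2r}^+$ be a member with $\rho(h_1)$ least. We claim that the union of the family lies in $h_1D_{4r}^+$.

We argue by induction. Delete $h_1D_{2r}^+$. Each remaining component meets it, and lies in some $h_2D_{4r}^+$ with $\rho(h_2)\geq\rho(h_1)$ and $h:=h_1^{-1}h_2\notin K$. For $i=1,2$, the set $h_i^{-1}D_{2r}^-$ meets $D_{2r}^-$ and has diameter less than $r$, so $\xi^-\in h_iD_{4r}^-$. Thus $h$ is a $4r$-return. If $h^{-1}$ were forward, then \eqref{dist} applied to $h_1=h_2h^{-1}$ would give $|h_1'(0)|<|h_2'(0)|$, which is false. So $h$ is forward. Now $hD_{4r}^+$ has diameter less than $r$ and meets $D_{2r}^+$. It therefore lies in $D_{4r}^+$, and the claim follows.

Let $U^+$ be the union of $D_r^+$ and all cells joined to it by a finite chain of cells. Chains have diameter less than $r$ by the claim, so $U^+\subseteq D_{2r}^+$. Define $U^-$ in the same way from the sets $h^{-1}D_{2r}^-$. If $h\notin K$ and $hU^\pm$ meets $U^\pm$ for both signs, then $h$ is a $2r$-return, and after inversion we may assume it is forward. The cell $hD_{2r}^+$ meets $U^+$, so it is contained in $U^+$. Likewise $h^{-1}D_{2r}^-\subseteq U^-$, and hence $h\in G$.

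Finally, if $h\in G$ then $h^{-1}U^+\supseteq U^+$. By \eqref{dist}, $h^{-1}$ is not forward, so $h$ is. A product of elements of $G$ contracts $U^+$, so it is not in $K$, and it lies in $G$.
\end{proof}

A coset $hK$ is a \emph{gate} of a pair $(x,y)\in\overline\B\times\overline\B$ if $x\in hU^-$ and $y\in hU^+$. The geodesic from $x$ to $y$ then passes at distance less than $1$ from $h(0)$, and we locate the gate at its nearest point. Write $hK<h'K$ if $h^{-1}h'\in G$. By Lemma \ref{Lnice}, this totally orders the gates of any pair. It is their order along the geodesic, because the elements of $G$ are forward. If $hK<h'K$, then $hU^-\subseteq h'U^-$ and $h'U^+\subseteq hU^+$. Consequently every coset between two gates is a gate.

Call the elements of $\mathcal P:=G\setminus G\cdot G$ \emph{primes}, and put
\begin{align*}
\mathcal A&:=\{a:0\in aU^-,\mbox{ and }0\notin hU^-\mbox{ whenever }hK<aK\},\\
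\mathcal B&:=\{b:b(0)\in U^+,\mbox{ and }b(0)\notin hU^+\mbox{ for all }h\in G\}.
\end{align*}
Let $\mathcal E$ be the set of $g$ for which $(0,g(0))$ has no gate. The inclusions above show that, for
\begin{equation}\label{fact}
g=aw_1\cdots w_jb\qquad(a\in\mathcal A,\ w_i\in\mathcal P,\ b\in\mathcal B,\ j\geq0),
\end{equation}
the gates of $(0,g(0))$ are exactly the cosets $aw_1\cdots w_iK$, $0\leq i\leq j$. Conversely, $(0,g(0))$ has finitely many gates by discreteness. If it has $j+1$, each choice of representatives gives one factorization \eqref{fact}. So $g$ has exactly $N^{j+1}$ factorizations.

If $y$ is typical, every geodesic ending at $y$ has gates arbitrarily close to $y$. A typical $y\in U^+$ lies in $wU^+$, with $w$ prime, exactly when $wK$ is the gate of $(\xi^-,y)$ which follows $K$. A typical $y$ lies in $aU^+$, with $a\in\mathcal A$, exactly when $aK$ is the first gate of $(0,y)$. Together with the same statements in the reverse direction, this gives, $\mu$-almost everywhere,
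\begin{equation}\label{tile}
\sum_{w\in\mathcal P}1_{wU^+}=N1_{U^+},\quad\sum_{w\in\mathcal P}1_{w^{-1}U^-}=N1_{U^-},\quad\sum_{a\in\mathcal A}1_{aU^+}=\sum_{b\in\mathcal B}1_{b^{-1}U^-}=N.
\end{equation}

\subsection{The lengths of the factors}
We use a growth-tightness theorem of Yang \cite[Theorem C]{Y}. It applies because $\delta>k/2$ makes the action of $\Gamma$ statistically convex-cocompact. It provides $R>0$ with the following property. For each $\gamma\in\Gamma$, consider the set of $g$ for which no $t\in\Gamma$ has both $t(0)$ and $t\gamma(0)$ within $R$ of the segment from $0$ to $g(0)$. This set has critical exponent less than $\delta$.

\begin{lemma}\label{Lgap}
For some $c>0$, we have $\sum_{g\in\mathcal E\cup\mathcal A\cup\mathcal B\cup\mathcal P}W(g)e^{c\rho(g)}<\infty$.
\end{lemma}

\begin{proof}
Using a typical point, choose $h_1,h_2,\gamma$ so that $h_1^{-1}(0,\gamma(0))$ and $h_2^{-1}(\gamma(0),0)$ are both very close to $(\xi^-,\xi^+)$. If they are close enough, then every oriented geodesic passing within $R+1$ of both $0$ and $\gamma(0)$ has $h_1K$ or $h_2K$ as a gate. This gate lies between the two passages, at distance more than $R+10$ from both points.

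For $g$ in $\mathcal E$, $\mathcal A$, $\mathcal B$ or $\mathcal P$, consider respectively the pair $(0,g(0))$, $(0,g\xi^+)$, $(\xi^-,g(0))$ or $(\xi^-,g\xi^+)$. The $1$-neighborhood of its geodesic contains the segment from $0$ to $g(0)$. The pair has no gate strictly between the points nearest to $0$ and $g(0)$. Hence $g$ belongs to the set in Yang's theorem.
\end{proof}

\begin{lemma}\label{Ltail}
If $\alpha\leq1$, then
\[N^{-2}\sum_{w\in\mathcal P,\ |w|>t}m(U^-\times wU^+)=\kappa t^{-\alpha}(1+O(t^{-\eps})).\qquad(t\to\infty)\]
\end{lemma}

\begin{proof}
Consider the triples $(x,y,H)$, where $x,y\in\Lambda$ and the geodesic from $x$ to $y$ has an excursion of size greater than $t$ in the horoball $H$. Give this set the product of $m$ and counting measure. By invariance, all functions $\chi\geq0$ with $\sum_{g\in\Gamma}\chi\circ g=1$ almost everywhere have the same integral $\Theta(t)$. We make two choices of $\chi$.

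First, let $\Delta_j\subset\R^{d-1}$ be the set projecting onto a fundamental parallelepiped of $T_j$ in $V_j$. Let $\chi=[P_j:T_j]^{-1}$ if $H$ is the horoball of $P_j$ and $\sigma_jx\in\Delta_j$, and let $\chi=0$ otherwise. In the coordinates $\sigma_j$ we have $dm=|x-y|^{-2\delta}d\mu_j\,d\mu_j$. For limit points $x\in\Delta_j$ and $y\in p\Delta_j$, the vector $y-x$ is within $O(1)$ of the translation vector of $p$, and the size is $\|p\|_j+O(1)$. Sum over $p$ and compare with an integral. The cusps with $k_j<k$ contribute $O(t^{-\alpha-1})$, so
\[\Theta(t)=\kappa t^{-\alpha}(1+O(1/t)).\]

Second, almost every geodesic is divided by its gates into bounded segments, and each excursion lies in exactly one of them. Let $\chi=1/N$ if the last gate before the excursion is $K$, and let $\chi=0$ otherwise. Then
\[\Theta(t)=N^{-2}\sum_{w\in\mathcal P}\int_{U^-\times wU^+}n_t\,dm,\]
where $n_t$ counts the excursions of size greater than $t$ between the gates $K$ and $wK$. Note that $n_t\ll1+\rho(w)$ and $m(U^-\times wU^+)\asymp W(w)$.

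Put $T=\log^2t$. By Lemma \ref{Lgap}, the primes with $\rho(w)>T$ contribute $O(t^{-2\alpha})$, both here and to the sum in the lemma. Suppose that $\rho(w)\leq T$ and that, for some geodesic, two of the excursions have size greater than $t^{3/4}$. Then $w=g_1p_1g_2p_2g_3$, where the $p_i$ are parabolic of length $\gg t^{3/4}$, and $\rho$ is additive up to $O(1)$. By \eqref{par}, these primes contribute $O(T^4t^{-3\alpha/2})$. For all other primes, \eqref{sizes} gives
\[n_{t+CTt^{3/4}}\leq1_{\{|w|>t\}}\leq n_{t-CTt^{3/4}}.\]
The lemma follows from the formula for $\Theta$.
\end{proof}

\subsection{Regeneration}
Let $\bar\mu$ be the normalized restriction of $\mu$ to $U^+$, and let $\beta:=e^{-4\delta}/2$. For functions $f$ on $U^+$ and $w\in\mathcal P$, define
\[L_wf:=N^{-1}|w'|^\delta f\circ w,\qquad L:=\sum_{w\in\mathcal P}L_w,\qquad\Pi f:=\beta\bar\mu(f)1,\qquad Q:=\mathrm{Id}-\Pi.\]
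By \eqref{tile}, $\bar\mu(Lf)=\bar\mu(f)$. Let $\mathcal C(A)$ be the cone of positive functions with $A$-Lipschitz logarithm. By \eqref{dist}, each $L_w$ maps $\mathcal C(8\delta)$ into $\mathcal C(4\delta)$, and $f_a:=N^{-1}|a'|^\delta\in\mathcal C(4\delta)$ for $a\in\mathcal A$. If $f\in\mathcal C(4\delta)$, then $Qf\geq f/2$, and hence $Qf\in\mathcal C(8\delta)$.

A \emph{marked factorization} is a factorization \eqref{fact} in which some of the $j+1$ gates are marked. Its weight is the positive number
\[W(b)\,(Y_jL_{w_j}\cdots Y_1L_{w_1}Y_0f_a)(b(0)),\]
where $Y_i=\Pi$ at marked gates and $Y_i=Q$ at the others. By the chain rule, the sum over all markings is $N^{-j-1}W(g)$. Thus \emph{the marked factorizations of $g\notin\mathcal E$ have total weight $W(g)$}.

If there is a mark, cut at all the marks. This produces a \emph{head}, a sequence of \emph{blocks}, and a \emph{tail}. As $\Pi$ has rank one, the weight is the product of the following weights:
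\begin{align*}
\mbox{head }aw_1\cdots w_i\ (i\geq0):&\qquad\beta\bar\mu(L_{w_i}Q\cdots L_{w_1}Qf_a),\\
\mbox{block }w_1\cdots w_i\ (i\geq1):&\qquad\beta\bar\mu(L_{w_i}Q\cdots QL_{w_1}1),\\
\mbox{tail }w_1\cdots w_ib\ (i\geq0):&\qquad W(b)\,(QL_{w_i}\cdots QL_{w_1}1)(b(0)).
\end{align*}
The blocks with $i$ primes have total weight $\beta(1-\beta)^{i-1}$, so the block weights form a probability distribution. Functions in $\mathcal C(8\delta)$ are comparable to their means. Hence the heads, the tails and the unmarked factorizations with $i$ primes have total weight $O((1-\beta)^i)$.

\begin{lemma}\label{Lmass}
Let $\omega:=N/(\beta\,m(U^-\times U^+))$. The heads have total weight $1/\mu(U^+)$, and the tails have total weight $\omega\mu(U^+)$. The expected number of occurrences of a prime $w$ in a block is $\omega N^{-2}m(U^-\times wU^+)$.
\end{lemma}

\begin{proof}
The heads have total weight $\sum_a\bar\mu(f_a)$, which equals $1/\mu(U^+)$ by \eqref{tile}. Put
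\[\psi(y):=\int_{U^-}|x-y|^{-2\delta}d\mu(x),\]
so that $\psi\in\mathcal C(4\delta)$ and $\bar\mu(\psi)=m(U^-\times U^+)/\mu(U^+)$. By \eqref{mob} and conformality,
\[|g'(y)|^\delta\psi(gy)=\int_{g^{-1}U^-}|x-y|^{-2\delta}d\mu(x).\]
So \eqref{tile} gives $L\psi=\psi$ and $\sum_bW(b)\psi(b(0))=N$. Iterating $\psi=QL\psi+\Pi\psi$, we obtain
\[\psi_0:=\sum_{i\geq0}(QL)^i1=\frac\psi{\beta\bar\mu(\psi)}.\]
The tails have total weight $\sum_bW(b)\psi_0(b(0))$. The probability that a block has $w$ in position $i+1$ is $\bar\mu(L_w(QL)^i1)$, so the expected number of occurrences is $\bar\mu(L_w\psi_0)$. Both claims follow by substitution.
\end{proof}

A \emph{string} is a sequence of letters $(a)w_1\cdots w_j(b)$, in which $a\in\mathcal A$ and $b\in\mathcal B$ are optional. Give it the weight $N^{-j}W(g)$, where $g$ is its product. By \eqref{dist} and positivity, all the ways of dividing a given string into a head, blocks and a tail, as appropriate to its type, together weigh at most a constant times the string.

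\begin{lemma}\label{Lstring}
For $M\geq1$ and $n\geq3$, the strings with at most $M$ letters whose product has word length $n$ have total weight $O((M\log n)^Cn^{-1-\alpha})$. If $\alpha\leq1$, the strings with at most $M$ letters which contain two primes of length greater than $t\geq1$ have total weight $O(M^3t^{-2\alpha})$.
\end{lemma}

\begin{proof}
By \eqref{dist}, $W(uv)\asymp W(u)W(v)$ whenever a string is cut into two parts $u,v$. Since $\bar\mu(L^j1)=1$, the strings with exactly $j$ primes have total weight $O(1)$. Cutting around two primes and using Lemma \ref{Ltail} proves the second claim. Similarly, by Lemma \ref{Lgap}, the strings containing a letter with $\rho>\log^2n$ weigh $O(M^2e^{-c\log^2n})$.

The remaining strings have $\rho(g)\leq M\log^2n$. As with \eqref{fact}, the product and the type of a string determine its gates, so the strings with product $g$ weigh $O(W(g))$ in total. Now apply Lemma \ref{Lgeo}(d).
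\end{proof}

\subsection{Making word length additive}
Suppose that $u^{-1}(0)\in U^-$ and $v(0)\in U^+$. By Lemma \ref{Lgeo}(c),
\begin{equation}\label{min}
|uv|=\min_{h\in\Omega}(|uh|+|h^{-1}v|)=|u|+|v|+O(1).
\end{equation}
Fix $v_0$ with $v_0(0)\in U^+$. The \emph{state} of $u$ is the function
\[s_u(v):=|uv|-|uv_0|\qquad(v(0)\in U^+).\]
It is determined by the bounded integer vector $(|uh|-|u|)_{h\in\Omega}$, so there are finitely many states. For $w\in G$ we have $s_{uw}(v)=s_u(wv)-s_u(wv_0)$, which depends only on $s_u$ and $w$. Appending independent random blocks therefore defines a finite Markov chain.

This chain need not be irreducible. Choose a \emph{base state} in each of its closed irreducible classes. From any state, the time needed to reach a base state has an exponential tail. A \emph{cycle} at a base state $s$ is the sequence of blocks from $s$ up to the first return to $s$. The number $\theta$ of its blocks has an exponential tail, and we denote its mean by $\theta_s$. The probability that a cycle has more than $M$ letters is $O(e^{-c\sqrt M})$.

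If the cycle has product $\gamma$, define its \emph{length} by $X_s:=s(\gamma v_0)$. For $s_u=s$ we have $s_{u\gamma}=s$, and hence
\begin{equation}\label{add}
|u\gamma v|=|uv|+X_s\qquad(v(0)\in U^+).
\end{equation}
By \eqref{min}, $X_s=|\gamma|+O(1)$. Moreover $X_s$ is a positive integer, because $\gamma$ has infinite order and so $|u\gamma^iv_0|=|uv_0|+iX_s$ tends to infinity.

\begin{lemma}\label{Lcycle}
We have $\Pb(X_s=n)\ll n^{-1-\alpha}\log^Cn$ for $n\geq3$. If $\alpha\leq1$, then
\[\Pb(X_s>t)=\omega\theta_s\kappa\,t^{-\alpha}(1+O(t^{-\eps})).\qquad(t\to\infty)\]
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{Lstring} with $M=\log^4n$. Next let $n_t$ count the primes of length greater than $t$ in the cycle. By Wald's identity and Lemmas \ref{Ltail} and \ref{Lmass},
\[\E n_t=\omega\theta_s\kappa\,t^{-\alpha}(1+O(t^{-\eps})).\]
Put $M=\log^4t$. Discard the cycles with more than $M$ letters, and those with two primes of length greater than $t^{3/4}$. By Lemma \ref{Lstring}, their probability, even when weighted by the number of letters, is $O(M^4t^{-3\alpha/2})$. In the other cycles, $X_s$ is within $CMt^{3/4}$ of the length of the longest prime. For them $1_{\{X_s>t\}}$ lies between $n_{t+CMt^{3/4}}$ and $n_{t-CMt^{3/4}}$, and the second claim follows.
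\end{proof}

\subsection{A renewal estimate}

\begin{lemma}\label{Lren}
Let $X$ be a positive integer random variable with $\Pb(X=n)\ll n^{-1-\alpha}\log^Cn$, and let $q$ be the greatest common divisor of its values. If $\alpha\leq1$, assume that $\Pb(X>t)=\varkappa t^{-\alpha}(1+O(t^{-\eps}))$ with $\varkappa>0$. Let $S_l$ be a sum of $l$ independent copies of $X$, and put $r(n):=\sum_{l\geq0}\Pb(S_l=n)$. Then for $q\mid n$,
\[r(n)=qR_n(1+O(n^{-\eps})),\qquad R_n:=\begin{cases}(\pi\varkappa)^{-1}\sin(\pi\alpha)\,n^{\alpha-1}&\mbox{if }\alpha<1,\\ \varkappa^{-1}I(Bn)&\mbox{if }\alpha=1,\\ 1/\E X&\mbox{if }\alpha>1.\end{cases}\]
When $\alpha=1$, the constant $B>0$ is determined by $1-\E e^{-zX}=\varkappa z\log(B/z)+O(|z|^{1+\eps})$ as $z\to0$.
\end{lemma}

\begin{proof}
Dividing $X$ by $q$, we may assume that $q=1$. Put $f(z):=\E e^{-zX}$. Then
\[1-f(z)=(1-e^{-z})\sum_{n\geq0}\Pb(X>n)e^{-nz}.\]
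As $z\to0$ with $\Re z\geq0$, it follows that
\[1-f(z)=\begin{cases}\varkappa'z^\alpha+O(|z|^{\alpha+\eps})&\mbox{if }\alpha<1,\\ \varkappa z\log(B/z)+O(|z|^{1+\eps})&\mbox{if }\alpha=1,\\ z\E X+O(|z|^{1+\eps})&\mbox{if }\alpha>1,\end{cases}\]
where $\varkappa':=\varkappa\int_0^\infty x^{-\alpha}e^{-x}dx$. In the first case, compare termwise with $\varkappa\sum n^{-\alpha}e^{-nz}$ for $n\leq|z|^{-1-\eta}$, where $\eta>0$ is small. Both remainders are $O(|z|^{\alpha-1+\alpha\eta})$ by partial summation. In particular $|1-f(it)|\gg|t|$ on $[-\pi,\pi]$.

Suppose first that $\alpha\geq1$. Cauchy's formula on the slit plane gives
\[\int_0^\infty\frac{dt}{(z+t)(\pi^2+\log^2t)}=\frac1{\log z}-\frac1{z-1},\quad\mbox{so}\quad\int_0^\infty e^{-zx}I(x)\,dx=\frac1{z\log(1/z)}+\frac1{z-1}.\]
Since $I$ is bounded and monotone, the corresponding series differs from the integral by $O(1)$ near $z=0$. Hence, in both cases,
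\[D(z):=\sum_{n\geq0}(r(n)-R_n)e^{-nz}=\frac1{1-f(z)}-\sum_{n\geq0}R_ne^{-nz}=O(|z|^{\eps-1}).\]
The second differences of $R_n$ are $O(n^{-2})$. So $(1-e^{-z})^2\sum R_ne^{-nz}$, like $f$, is $\frac12$-H\"older on $\Re z\geq0$. By dominated convergence and periodicity,
\[r(n)-R_n=\frac1{4\pi}\int_{-\pi}^\pi\big(D(it)-D(it+i\pi/n)\big)e^{int}\,dt.\]
The range $|t|\leq n^{-1/10}$ contributes $O(n^{-\eps/10})$. Elsewhere the integrand is $O(|t|^{-3}n^{-1/2})=O(n^{-1/5})$. As $R_n\gg1/\log n$, this proves the lemma for $\alpha\geq1$.

Now let $\alpha<1$, and let $\mathfrak g$ be the stable density with Laplace transform $\exp(-\varkappa'z^\alpha)$. On $[-\pi,\pi]$ we have
\[|f(it)^l-\exp(-l\varkappa'(it)^\alpha)|\ll l|t|^{\alpha+\eps}e^{-cl|t|^\alpha}.\]
Fourier inversion gives, uniformly in $n$,
\[\Pb(S_l=n)=l^{-1/\alpha}\mathfrak g(nl^{-1/\alpha})+O(l^{-(1+\eps)/\alpha}).\]
Sum this over $l>n^{\alpha-\eta}$. If $\eta$ is small, the errors total $O(n^{\alpha-1-\eps/2})$. Since $\mathfrak g$ is bounded and unimodal, $x\mathfrak g(x)$ is bounded and of bounded variation. The main terms therefore total
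\[\int_0^\infty l^{-1/\alpha}\mathfrak g(nl^{-1/\alpha})\,dl+O(n^{\alpha-1-\eta}).\]
As a function of $n\in(0,\infty)$, the integral has Laplace transform $1/(\varkappa'z^\alpha)$, so it equals $R_n$.

For $l\leq n^{\alpha-\eta}$, put $y=n^{1-\eta/4}$. The probability that $S_l=n$ and some summand exceeds $y$ is at most $l\max_{j>y}\Pb(X=j)$. The sum of these bounds over $l$ is $O(n^{\alpha-1-\eta})$. The probability that $S_l=n$ and no summand exceeds $y$ is at most
\[e^{-n/y}\big(\E[e^{X/y};X\leq y]\big)^l\leq\exp(-n^{\eta/4}+Cly^{-\alpha}).\]
This is negligible, as $ly^{-\alpha}\leq1$.
\end{proof}

Lemmas \ref{Lcycle} and \ref{Lren} apply to every $X_s$. When $\alpha=1$, they produce a constant $B_s$ for each base state.

\begin{lemma}\label{LB}
If $\alpha=1$, then $B_s$ does not depend on $s$.
\end{lemma}

\begin{proof}
For small $z>0$, define $\Phi_s(z)>0$ by $\E e^{\Phi_s(z)\theta-zX_s}=1$. This is possible because $\theta$ has an exponential moment, and $\Phi_s(z)\ll z\log(1/z)$. Let $\gamma_i$ be the product of $i$ independent blocks. For small $\Phi>0$, consider the series
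\[\sum_{i\geq0}e^{\Phi i}\,\E e^{-z|\gamma_i|}.\]
By \eqref{min}, we may replace $|\gamma_i|$ by $s(\gamma_iv_0)$ without affecting convergence. Decomposing at the returns to $s$ then gives a finite positive multiple of $\sum_l(\E e^{\Phi\theta-zX_s})^l$. Thus the series converges exactly when $\Phi<\Phi_s(z)$, and so $\Phi_s$ does not depend on $s$.

By the Cauchy--Schwarz inequality, $\E[\theta(1-e^{-zX_s})]\ll z^{1/3}$. Hence
\[1-\E e^{-zX_s}=\E\big[e^{-zX_s}(e^{\Phi_s(z)\theta}-1)\big]=\theta_s\Phi_s(z)(1+O(z^{1/3})).\]
It follows that $\omega\kappa\log(B_s/z)=\Phi_s(z)/z+o(1)$ as $z\to0$, which proves the lemma.
\end{proof}

\subsection{Proof of (a)}
If $\alpha\leq1$, put $e_s:=1/(\omega\theta_s)$, and when $\alpha=1$ let $B$ be the common value of the $B_s$. If $\alpha>1$, put $e_s:=1/\E X_s$ and, for the moment, $A_n:=1$. Let $q_s$ be the greatest common divisor of the values of $X_s$, and let $q$ be the least common multiple of the $q_s$. We have shown that the renewal sequence of $X_s$ satisfies
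\begin{equation}\label{rs}
r_s(n)=q_se_s1_{\{q_s\mid n\}}A_n(1+O(n^{-\eps})).
\end{equation}

Fix an integer $J\geq0$. Each mark of a marked factorization carries a state, namely the state of the product of the letters before it. At most one base state can occur among these. Call the factorization \emph{short} if base states occur at most $2J$ times, and a \emph{core at $s$} if the base state $s$ occurs exactly $2J+1$ times.

A short factorization or a core is either unmarked or consists of at most $2J+4$ parts. These are a head, the blocks before the first base state, at most $2J$ cycles, an incomplete cycle, and a tail. Each kind of part has finite total weight, equal to $1$ for cycles. The parts with more than $\log^4n$ letters have weight $O(e^{-c\log^2n})$. By Lemma \ref{Lstring}, the short factorizations and cores of word length $n\geq3$ therefore have total weight
\begin{equation}\label{short}
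O\big(((J+1)\log n)^Cn^{-1-\alpha}\big).
\end{equation}
The same bound holds for the elements of $\mathcal E$ of length $n$, by Lemmas \ref{Lgeo}(d) and \ref{Lgap}.

Every marked factorization which is not short arises in exactly one way by inserting a sequence of cycles at the middle occurrence of $s$ in a core. Let $g_0=uv$ be the product of the core, cut at that occurrence, and let $g$ be the new product. The weights multiply. By \eqref{add}, $|g|$ is $|g_0|$ plus the lengths of the inserted cycles. Both $g(0)$ and $g_0(0)$ lie in $uU^+$, and both $g^{-1}(0)$ and $g_0^{-1}(0)$ lie in $v^{-1}U^-$. These sets have diameter $O(100^{-J})$, since $u$ and $v$ each contain at least $J$ primes. For $\|\varphi\|\leq1$ we conclude that
\[Z_n(\varphi)=\sum_s\sum_{\text{cores at }s}\mathrm{weight}\cdot\varphi(g_0(0),g_0^{-1}(0))\,r_s(n-|g_0|)+O(100^{-J}Z_n(1))\]
up to the error \eqref{short}. The last term is absent when $\varphi=1$.

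Let $H_s$ be the total weight of the heads, each multiplied by the probability that the chain started from its state reaches $s$. By Lemma \ref{Lmass}, $\sum_sH_s=1/\mu(U^+)$. The incomplete cycles at $s$, including the empty one, have total weight $\sum_{i\geq0}\Pb(\theta>i)=\theta_s$. So the cores at $s$ have total weight $H_s\theta_s\omega\mu(U^+)$, whatever $J$ is. Define
\[\nu_n^J(\varphi):=\sum_sq_se_s\sum_{\substack{\text{cores at }s\\|g_0|\equiv n\ (\mathrm{mod}\ q_s)}}\mathrm{weight}\cdot\varphi(g_0(0),g_0^{-1}(0)).\]
This is $q$-periodic in $n$. The mean of $\nu_n^J(1)$ over a period is $\sum_se_sH_s\theta_s\omega\mu(U^+)$, which equals $1$ if $\alpha\leq1$. If $\alpha>1$, call this positive number $B$, and replace $A_n$ by $B$ and $e_s$ by $e_s/B$. The mean is then $1$ in all cases.

For $|g_0|\leq\sqrt n$ we use \eqref{rs} and $A_{n-|g_0|}=A_n(1+O(n^{-\eps}))$. By \eqref{short}, the cores with $|g_0|>\sqrt n$ have total weight $O((J+1)^Cn^{-\eps})$, and $r_s(n-|g_0|)\ll A_n$ for $|g_0|\leq n/2$. For $|g_0|>n/2$ we combine \eqref{short} with $\sum_{l\leq n}r_s(l)\ll nA_n$. Taking first $J=0$ and $\varphi=1$, we get $Z_n(1)\ll A_n$. Then, for all $J$ and $\|\varphi\|\leq1$,
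\begin{equation}\label{final}
A_n^{-1}Z_n(\varphi)=\nu_n^J(\varphi)+O\big(100^{-J}+(J+1)^Cn^{-\eps}\big).
\end{equation}
Letting $n\to\infty$ in a residue class shows that $|\nu_n^J(\varphi)-\nu_n^{J'}(\varphi)|\ll100^{-J}$ for $J'\geq J$. Hence the measures $\nu_n^J$ converge, at this rate, to measures $\nu_n$. Taking $J=\lceil\log n\rceil$ in \eqref{final} proves (a).

As a limit of $A_n^{-1}Z_n$ along a residue class, $\nu_n$ is supported on $\Lambda\times\Lambda$. Every element of length $n+1$ is adjacent to one of length $n$, so $Z_{n+1}(1)\ll Z_n(1)$. If one $\nu_n$ vanished, they would therefore all vanish. This is impossible, as their mean mass is $1$.

\subsection{Proof of (b)}
By (a), the probability measure $\bar\nu:=(\nu_1+\cdots+\nu_q)/q$ is the weak limit of $\sum_{l\leq n}Z_l/\sum_{l\leq n}A_l$. Fix $\gamma\in\Gamma$. The word ball of radius $n$ and its translate by $\gamma$ differ within boundedly many spheres, whose weight is $O(A_n)=o(\sum_{l\leq n}A_l)$. Also $W(\gamma g)=|\gamma'(g(0))|^\delta W(g)$, and $|(\gamma g)^{-1}(0)-g^{-1}(0)|\to0$ as $|g|\to\infty$. Thus
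\[\int\varphi(x,y)\,d\bar\nu=\int|\gamma'(x)|^\delta\varphi(\gamma x,y)\,d\bar\nu.\]
For each continuous $f\geq0$, the first marginal of $f(y)\,d\bar\nu(x,y)$ is therefore $\delta$-conformal, and so it is a multiple of $\mu$. Hence $\bar\nu=\mu\otimes\mu'$ for some probability measure $\mu'$. The map $g\mapsto g^{-1}$ preserves $W$ and word length, so $\bar\nu$ is symmetric and $\mu'=\mu$. This completes the proof. \qed

\begin{remark}
To return to the Farey map, take $\Gamma=\mathrm{PGL}_2(\Z)$, generated by the two inverse branches of $F$ and their inverses. The positive words of length $n$ are the elements of length $n$ for which $g(i)$ lies on or below the geodesic from $0$ to $1$ and $\Re g^{-1}(i)<0$. Up to a power-saving error, $\lambda(F^{-n}[u,1])$ is then $Z_n(\varphi)$ for a piecewise Lipschitz $\varphi$. Since $\nu_n\leq q\,\mu\otimes\mu$, smoothing $\varphi$ only reduces $\eps$. By \eqref{farey}, the resulting periodic factor is constant, and so
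\[\lambda(F^{-n}[u,1])=\log(1/u)\,I(Bn)+O_u(n^{-\eps}).\qquad(n\to\infty)\]
The estimate of \cite{H} is the first term in the expansion of $I$.
\end{remark}

\end{document}
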